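\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fe}{\mathfrak{e}}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Fr}{Fr}

\title{Sparse Abelian High-Dimensional Expanders\\ from Locally Affine Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct Cayley complexes over $\bF_2^n$, of any fixed dimension and with arbitrarily good two-sided local spectral expansion, whose degree is quasi-polynomial in $n$. In dimension at least $3$, the best previous bound was $2^{n^\epsilon}$. In dimension at most $7$ we achieve degree polynomial in $n$, which was known only in dimension $2$. Every edge of our complexes lies in a bounded number of faces, so we also obtain bounded-degree Grassmannian complexes with arbitrarily good local expansion.

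Both results come from an operation that raises the dimension of a Grassmannian expander by one. Its input is a space of functions on a finite group that are affine along the cosets of certain subgroups. We find many such functions by a Golod--Shafarevich count in general dimension, and from the basic representation of the affine Lie algebra of type $E_8$ in dimension at most $7$.
\end{abstract}

\tableofcontents

\section{Introduction}

A Cayley graph over $\bF_2^n$ needs at least $n$ generators to be connected, and $O(n)$ random generators already make it an excellent expander \cite{AR94}. The corresponding problem for high-dimensional expanders (HDXs) is far less well understood. Bounded-degree HDXs can be built from nonabelian groups \cite{LSV05,KO18}. Over $\bF_2^n$, however, every triangle is a three-term linear relation among the generators. A sparse Cayley HDX is therefore a code that has large dimension despite satisfying a highly redundant system of weight-$3$ parity checks.

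Golowich \cite{Gol23} gave the first Cayley complexes over $\bF_2^n$ with arbitrarily good local expansion and degree $2^{o(n)}$. His complexes have degree $2^{O(\sqrt n)}$ in every fixed dimension. Dikstein, Liu, and Wigderson \cite{DLW25} iterated his construction to reach degree $2^{n^\epsilon}$ for every fixed $\epsilon>0$. Recently Mao \cite{Mao26} achieved degree polynomial in $n$ in dimension $2$. He also obtained weighted $d$-dimensional complexes of linear degree whose codimension-two links have expansion $1/d$. He left open whether polynomial degree is possible for $d\geq3$ with expansion below $1/d$.

In this paper, we reduce the degree to $2^{(\log n)^{O(1)}}$ in every dimension, and we show that polynomial degree is possible for all $d\leq7$ with arbitrarily good expansion. We do not achieve polynomial degree for $d\geq 8$, nor linear degree for any $d$.

\subsection{Background}

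All simplicial complexes in this paper are finite and pure, and their top faces are weighted uniformly. Logarithms are in base $2$. For a weighted graph $\bfG$, let $\lambda(\bfG)$ be the second largest absolute value of an eigenvalue of its random walk matrix, counted with multiplicity.

\begin{definition}
Let $Y$ be a $d$-dimensional simplicial complex, and let $\sigma$ be a face with $0\leq|\sigma|\leq d-1$. The \textbf{link graph} $\bfG_\sigma$ has as vertices those $v\notin\sigma$ for which $\sigma\cup\{v\}$ is a face. The weight of an edge $\{v,v'\}$ is the number of top faces containing $\sigma\cup\{v,v'\}$. The \textbf{local expansion} of $Y$ is $\lambda(Y)=\max_\sigma\lambda(\bfG_\sigma)$. The \textbf{degree} $\deg(Y)$ is the largest number of faces containing one vertex.
\end{definition}

A \textbf{Cayley complex over $\bF_2^n$} is a translation-invariant complex with vertex set $\bF_2^n$. Following \cite{Gol23}, we generate such complexes from \textbf{Grassmannian complexes}, which are downward closed families of linear subspaces. If the maximal subspaces of such a family $X$ have dimension $d$, then the Cayley complex has top faces $\{x,x+a_1,\dots,x+a_d\}$, where $a_1,\dots,a_d$ ranges over the bases of these subspaces. It is a good local expander whenever $X$ is. Our task is thus to construct an expanding $X$ that contains few vectors but spans a space of large dimension.

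\subsection{Main results}

Our first result applies in every dimension.

\begin{theorem}[Informal statement of Theorem~\ref{thm:quasi}]\label{thm:quasiinf}
For every $d\geq3$ and $\lambda>0$, there is an infinite family of $d$-dimensional Cayley complexes $Y$ over $\bF_2^n$ with $\lambda(Y)\leq\lambda$ and
\[
\deg(Y)\leq 2^{(\log n)^{C_d}},
\]
where $C_d$ depends only on $d$.
\end{theorem}

In terms of the number $N=2^n$ of vertices, the degree is $2^{(\log\log N)^{C_d}}$, compared with $2^{O(\sqrt{\log N})}$ in \cite{Gol23} and $2^{(\log N)^\epsilon}$ in \cite{DLW25}. Our second result is stronger in low dimensions.

\begin{theorem}[Informal statement of Theorem~\ref{thm:poly}]\label{thm:polyinf}
For every $2\leq d\leq7$ and $0<\lambda\leq1$, there is an infinite family of $d$-dimensional Cayley complexes $Y$ over $\bF_2^n$ with $\lambda(Y)\leq\lambda$ and $\deg(Y)\leq n^{O(\log(2/\lambda))}$.
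\end{theorem}

The exponent has the same order as in Mao's two-dimensional construction. In both theorems, every edge lies in $O_{d,\lambda}(1)$ faces, whereas in \cite{Mao26} an edge lies in $O_\lambda(\log n)$ triangles. This property has the following consequence.

\begin{corollary}\label{cor:grass}
For every $d\geq3$ and $\lambda>0$, there is an infinite family of $\bF_2$-Grassmannian complexes with $d$-dimensional maximal subspaces and local expansion at most $\lambda$, in which every nonzero vector lies in $O_{d,\lambda}(1)$ faces.
\end{corollary}

Corollary~\ref{cor:grass} answers the question in \cite{Gol23} on low-degree Grassmannian HDXs, which goes back to \cite{DDFH18}. Kaufman and Tessler \cite{KT21} had constructed bounded-degree Grassmannian complexes over $\bF_q$ with expansion about $(q-1)/q$.

Golowich also showed that quotients of his complexes have $1$-homology of dimension $\Omega(\log^2N)$. Applied to our complexes, his method gives the following.

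\begin{corollary}\label{cor:hom}
For every $d\geq2$ and $\lambda>0$, there is an infinite family of $d$-dimensional Cayley complexes $Y$ over $\bF_2$-vector spaces with $\lambda(Y)\leq\lambda$ and $\dim H_1(Y;\bF_2)\geq2^{(\log N)^{\Omega_d(1)}}$, where $N$ is the number of vertices. For $d\leq7$, the bound improves to $N^{\Omega_\lambda(1)}$.
\end{corollary}

\subsection{Grassmannian HDXs from locally affine functions}

Let $X$ be an expanding complex of $r$-dimensional subspaces over a field $k$. Suppose that each of these subspaces is embedded as a subgroup of a finite group $G$, consistently on overlaps. We call a function on $G$ \emph{locally affine} if it is affine on every left coset of each of these subgroups.

Let $C$ be a space of locally affine functions. Evaluation maps $G$ into the dual space $C^*$, and it sends each coset to an $r$-dimensional affine subspace. The links of the resulting complex are copies of $X$, so this complex expands. Taking linear spans then produces subspaces of dimension $r+1$. By working over a subfield of $k$, we can avoid the points at infinity of these spans. The result is an expanding Grassmannian complex with $O(|G|)$ vectors, spanning a space of dimension at least $\dim C$.

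This operation builds on Mao's work. He introduced functions on a vector space that are affine along a set of directions, and his construction is essentially the case where $r=1$ and $G$ is abelian. The tensor decomposition of links in Lemma~\ref{lem:homog} generalizes his. Codes of functions that have low degree on cosets of root subgroups were studied earlier by Dinur, Liu, and Zhang \cite{DLZ25}.

\subsection{Overview of the dimension bounds}

What remains is to find a small group with many locally affine functions.

For Theorem~\ref{thm:quasiinf}, we count constraints. Say that $X$ is \emph{thin} in its span $W$ if the tensors $a\otimes b$, for $a,b$ in a common face, span only a small fraction of $W\otimes W$. For thin $X$, at least half of the dimensions in the space of polynomials of degree $32$ on $W$ are locally affine. Moreover, the complex that these polynomials produce is again thin. Iterating gives a constant-size thin expander of any dimension.

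We then apply the operation once more, with a growing nonabelian group. Thinness implies that the algebra with relations $ab=0$ grows exponentially, by the Golod--Shafarevich inequality \cite{GS64}. As in Golod's construction of infinite torsion groups (see the survey \cite{Ers12}), we take the group generated by the elements $1+a$. Truncating at degree $s$ gives a group of size $2^{2^{O(s)}}$, on which a weighted count finds $2^{2^{\Omega(s)}}$ independent locally affine functions.

For Theorem~\ref{thm:polyinf}, we write the functions down. Here $X$ consists of $6$-dimensional spaces of root elements in the Lie algebra $E_8$, and $G$ is a group of $249\times249$ matrices over $\bF_{q^m}$. The functions are the correlation functions of the basic representation of affine $E_8$ (see \cite{FZ92}). They are locally affine because the square of a root operator kills the highest weight vector, and $2^m$ of them are linearly independent.

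\subsection{Open questions}

\begin{itemize}
\item Is polynomial degree possible for $d\geq8$? The proof of Theorem~\ref{thm:polyinf} follows the long arm of the $E_8$ diagram, and it stops when this arm reaches the branch node.
\item Is degree $O_{d,\lambda}(n)$ possible, as asked in \cite{Gol23}? For small $\lambda$ this is open even when $d=2$, where we also do not know an exponent independent of $\lambda$.
\end{itemize}

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:lift} describes the operation that raises dimension and bounds its expansion. Sections~\ref{sec:quasi} and~\ref{sec:poly} prove Theorems~\ref{thm:quasiinf} and~\ref{thm:polyinf}, and can be read independently of each other. Section~\ref{sec:hom} treats homology.

\section{Preliminaries}\label{sec:prelim}

\subsection{Expansion}

The eigenvalues of a tensor product of graphs are the products of the eigenvalues of the factors, so $\lambda(\bfG\otimes\bfG')=\max\{\lambda(\bfG),\lambda(\bfG')\}$. In particular, replacing every vertex of a graph by the same number of copies does not change $\lambda$. We also use the trickle-down theorem.

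\begin{theorem}[\cite{Opp18}]\label{thm:trickle}
Let $\sigma$ be a face of a $d$-dimensional complex with $|\sigma|\leq d-2$. If $\bfG_\sigma$ is connected and $\lambda(\bfG_{\sigma\cup\{v\}})\leq\lambda<1$ for every vertex $v$ of $\bfG_\sigma$, then $\lambda(\bfG_\sigma)\leq\lambda/(1-\lambda)$.
\end{theorem}

Call a complex \textbf{regular} if the number of top faces containing a face depends only on the size of that face. The link graphs of a skeleton of a regular complex $Y$ are link graphs of $Y$, up to scaling. Hence such a skeleton has local expansion at most $\lambda(Y)$.

\subsection{Grassmannian and affine complexes}

Throughout, $k\subseteq K$ are finite fields of characteristic $2$. We consider $k$-subspaces of finite-dimensional $K$-vector spaces.

\begin{definition}
An \textbf{$r$-dimensional $k$-Grassmannian complex} in a $K$-vector space $W$ is given by a nonempty set $X$ of $r$-dimensional $k$-subspaces of $W$, called \textbf{facets}. Its \textbf{faces} are the subspaces of facets, and $S(X)$ is the set of nonzero vectors that lie in a facet. Its \textbf{basisification} $\beta(X)$ is the simplicial complex on $S(X)$ whose top faces are the unordered $k$-bases of facets. For $r\geq2$ we set $\lambda(X)=\lambda(\beta(X))$.
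\end{definition}

For $k=\bF_2$, such an $X$ has rank $r-1$ in the terminology of \cite{Gol23}. It is shown there that $\lambda(\beta(X))$ equals the local expansion of $X$ as a poset.

\begin{definition}
An \textbf{$r$-dimensional $k$-affine complex} in a $K$-vector space $V$ is a nonempty set $\cL$ of $r$-dimensional affine $k$-subspaces of $V$, called \textbf{flats}. Let $\beta(\cL)$ be the $r$-dimensional simplicial complex whose top faces are the affine bases of flats, and set $\lambda(\cL)=\lambda(\beta(\cL))$.

For a Grassmannian complex $X$, let $\Cay(X)=\beta(\{x+A:x\in\spn_{\bF_2}S(X),\ A\in X\})$.
\end{definition}

Thus $\Cay(X)$ is a connected Cayley complex over $\spn_{\bF_2}S(X)$, and all its vertex links are isomorphic to $\beta(X)$.

\begin{lemma}\label{lem:global}
Let $X$ have dimension $r\geq2$ and $\lambda(X)<1$. If $Y$ is a connected simplicial complex whose vertex links are all isomorphic to $\beta(X)$, then $\lambda(Y)\leq\lambda(X)/(1-\lambda(X))$. In particular, this holds for $Y=\Cay(X)$.
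\end{lemma}
\begin{proof}
The link graph of a nonempty face of $Y$ is a link graph of $\beta(X)$. For the empty face, apply Theorem~\ref{thm:trickle}.
\end{proof}

\section{Raising the dimension of a Grassmannian complex}\label{sec:lift}

In this section, we first turn an $r$-dimensional affine complex into an $(r+1)$-dimensional Grassmannian complex. We then obtain affine complexes from groups.

\subsection{Homogenizing an affine complex}

\begin{lemma}\label{lem:homog}
Let $\cL$ be an $r$-dimensional $k$-affine complex in $V$, with $r\geq1$ and vertex set $\Omega$. Assume that some $K$-linear map $c:V\to K$ equals $1$ on $\Omega$. Let $k'\subset k$ be a subfield with $|k|\geq|k'|^{r+1}$. Define $X'$ to be the set of all spaces
\[
\spn_{k'}\{\gamma_0v_0,\dots,\gamma_rv_r\},
\]
where $v_0,\dots,v_r$ is an affine basis of a flat and $\gamma_0,\dots,\gamma_r\in k$ are linearly independent over $k'$. Then $X'$ is an $(r+1)$-dimensional $k'$-Grassmannian complex with the following properties.
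\begin{enumerate}
\item\label{it:vec} $S(X')=\{\gamma v:\gamma\in k^\times,\ v\in\Omega\}$. The nonzero vectors of any one facet are multiples of points of a single flat.
\item\label{it:exp} $\lambda(X')\leq\max\{\lambda(\cL),\ |k'|^r/|k|\}$. If $\beta(\cL)$ is regular, then so is $\beta(X')$.
\item\label{it:deg} If every point of $\Omega$ lies in at most $D$ flats, then every vector of $S(X')$ lies in at most $D|k|^{(r+1)^2}$ facets.
\end{enumerate}
\end{lemma}
\begin{proof}
For a flat $\Lambda$, the space $\widehat\Lambda=\spn_k\Lambda$ has dimension $r+1$ over $k$. The map $c$ sends it to $k$, and $\Lambda=\{w\in\widehat\Lambda:c(w)=1\}$. Hence a tuple $(w_0,\dots,w_r)$ has the form $(\gamma_iv_i)_i$ in the statement exactly when it is a $k$-basis of some $\widehat\Lambda$ and the scalars $c(w_i)$ are independent over $k'$. Both conditions are preserved by $\mathrm{GL}_{r+1}(k')$. Therefore \emph{every} $k'$-basis of a facet of $X'$ has this form.

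A vector $\gamma v$ determines both $\gamma=c(\gamma v)$ and $v$. So the top faces of $\beta(X')$ correspond bijectively to the top faces of $\beta(\cL)$ with their vertices labeled by $k'$-independent elements of $k$. This proves item~\ref{it:vec}. Item~\ref{it:deg} follows, because a facet containing $\gamma v$ lies in $\widehat\Lambda$ for a flat $\Lambda\ni v$, and $\widehat\Lambda$ contains $|k|^{(r+1)^2}$ tuples of length $r+1$.

The number of ways to extend a $k'$-independent tuple in $k$ to one of length $r+1$ depends only on its length. This gives the claim about regularity. It also determines the link graphs. Let $\{\gamma_1v_1,\dots,\gamma_jv_j\}$ be a face with $0\leq j\leq r-1$, and put $U=\spn_{k'}\{\gamma_1,\dots,\gamma_j\}$. Up to scaling, the link graph of this face is
\[
\bfG_{\{v_1,\dots,v_j\}}\otimes\bfG_U .
\]
The first factor is a link graph of $\beta(\cL)$. The second has vertex set $k\setminus U$, with two elements adjacent when they are $k'$-independent modulo $U$.

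The graph $\bfG_U$ is complete multipartite with equal parts, one for each $k'$-line in $k/U$. If $P$ is the number of parts, then $\lambda(\bfG_U)=1/(P-1)$. Since $P-1\geq|k|/|k'|^{j+1}\geq|k|/|k'|^r$, item~\ref{it:exp} follows.
\end{proof}

\subsection{Affine complexes from groups}

\begin{definition}
Let $X$ be a $k$-Grassmannian complex. A \textbf{development} of $X$ is a finite group $G$ with a map $u:S(X)\cup\{0\}\to G$, such that the image of $u$ generates $G$ and the restriction of $u$ to each facet is a homomorphism.

A function $F:G\to K$ is \textbf{locally affine} if for all $g\in G$ and $A\in X$, the map $a\mapsto F(gu(a))-F(g)$ is $k$-linear on $A$. These functions form a $K$-vector space $\cC(G)$, which is invariant under left translation.
\end{definition}

For a subspace $C\subseteq\cC(G)$ and $g\in G$, write $\delta_g\in C^*$ for evaluation at $g$.

\begin{definition}
A subspace $C\subseteq\cC(G)$ is \textbf{separating} if it contains the constants, is invariant under left translation, and satisfies:
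\begin{itemize}
\item[(S1)] The functionals $\delta_{u(a)}$, for $a\in S(X)\cup\{0\}$, are distinct.
\item[(S2)] If $\delta_h=\delta_1$, then conjugation by $h$ permutes the subgroups $u(A)$, for $A\in X$.
\end{itemize}
\end{definition}

Conditions (S1) and (S2) hold automatically when $u$ and $g\mapsto\delta_g$ are both injective.

\begin{proposition}\label{prop:affine}
Let $(G,u)$ be a development of an $r$-dimensional complex $X$, and let $C$ be separating. Then the sets
\[
\Lambda_{g,A}=\{\delta_{gu(a)}:a\in A\}\qquad(g\in G,\ A\in X)
\]
form an $r$-dimensional $k$-affine complex $\cL$ in $C^*$. Every vertex lies in $|X|$ flats. The complex $\beta(\cL)$ is connected, and all its vertex links are isomorphic to $\beta(X)$.
\end{proposition}
\begin{proof}
Since $C$ is invariant under left translation, $G$ acts linearly on $C^*$ with $g\delta_h=\delta_{gh}$. The map $a\mapsto\delta_{u(a)}-\delta_1$ is $k$-linear on each facet, and by (S1) it is injective on $S(X)\cup\{0\}$. Hence the sets $\Lambda_{1,A}$ are distinct affine $k$-subspaces of dimension $r$. Each $\Lambda_{g,A}=g\Lambda_{1,A}$ is then also such a subspace.

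Suppose that $\Lambda_{g,A}$ contains $\delta_1$. Then $\Lambda_{g,A}=\Lambda_{h,A}$ for some $h\in gu(A)$ with $\delta_h=\delta_1$. By (S2), $hu(A)=u(A')h$ for some facet $A'$. Therefore $\Lambda_{h,A}=u(A')\delta_h=\Lambda_{1,A'}$. So the flats through $\delta_1$ are exactly the $\Lambda_{1,A}$, and $a\mapsto\delta_{u(a)}$ is an isomorphism from $\beta(X)$ to the link of $\delta_1$. The group $G$ permutes the flats and is transitive on vertices, so the same holds at every vertex. Finally, $\beta(\cL)$ is connected because the image of $u$ generates $G$.
\end{proof}

We may apply Lemma~\ref{lem:homog} to $\cL$, taking $c$ to be evaluation on the constant function $1$. We call the resulting complex $X'$ the \textbf{lift} of $X$ by $(G,C)$ over $k'$.

\begin{corollary}\label{cor:lift}
The lift $X'$ has the following properties.
\begin{enumerate}
\item $S(X')$ spans $C^*$ over $K$. In particular, $\dim_{\bF_2}\spn_{\bF_2}S(X')\geq\dim_KC$.
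\item If $r\geq2$ and $\lambda(X)<1$, then $\lambda(X')\leq\max\{\lambda(X)/(1-\lambda(X)),\ |k'|^r/|k|\}$.
\item Every vector of $S(X')$ lies in $O(1)$ facets, every edge of $\Cay(X')$ lies in $O(1)$ faces, and $\deg(\Cay(X'))=O(|G|)$. The implied constants depend only on $|X|$, $|k|$, and $r$.
\end{enumerate}
\end{corollary}
\begin{proof}
The $\delta_g$ span $C^*$ because $C$ is a space of functions on $G$. The remaining claims combine Proposition~\ref{prop:affine} with Lemmas~\ref{lem:global} and~\ref{lem:homog}, using $|S(X')|\leq|k||G|$.
\end{proof}

\section{Quasi-polynomial degree in every dimension}\label{sec:quasi}

In this section, we prove the following theorem.

\begin{theorem}\label{thm:quasi}
For every $d\geq3$ and $\lambda>0$, there are $d$-dimensional $\bF_2$-Grassmannian complexes $X$ with $n=\dim\spn S(X)$ arbitrarily large, such that $Y=\Cay(X)$ satisfies
\[
\lambda(X)\leq\lambda(Y)\leq\lambda,\qquad\log\deg(Y)\leq(\log n)^{32^d}.
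\]
Every edge of $Y$ lies in $O_{d,\lambda}(1)$ faces, and every vector of $S(X)$ lies in $O_{d,\lambda}(1)$ facets.
\end{theorem}

Corollary~\ref{cor:grass} is part of this statement. The proof is an induction that maintains the following property. We have not optimized the constants.

\begin{definition}
For a $k$-Grassmannian complex $X$ in $W$, let
\[
Q(X)=\spn_K\{a\otimes b:\ a,b\in A\text{ for some }A\in X\}\subseteq W\otimes_KW.
\]
Put $m=\dim_KW$. We say that $X$ is \textbf{thin} in $W$ if $S(X)$ spans $W$ over $K$ and $\dim Q(X)\leq2^{-41}m^2$.
\end{definition}

Since $Q(X)\neq0$, thinness forces $m\geq2^{20}$.

\subsection{Counting locally affine functions}\label{sec:count}

Let $B=K\oplus B_1\oplus\dots\oplus B_s$ be a finite-dimensional graded associative $K$-algebra with $B_1=W$. Assume that $ab=0$ whenever $a,b$ lie in a common facet of $X$. Then $u(a)=1+a$ is an injective homomorphism on each facet. So the group
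\[
G=\langle 1+a:a\in S(X)\rangle\subseteq1+B_1+\dots+B_s
\]
is a development of $X$. For any linear functional $\ell$ on $B$, we have $\ell(gu(a))-\ell(g)=\ell(ga)$. Hence the restriction of $\ell$ to $G$ is locally affine. These restrictions include the constants and distinguish the elements of $G$.

Give each linear coordinate on $B_i$ the weight $i$. Let $P_e$ be the space of functions $G\to K$ represented by polynomials of weighted degree at most $e$, and put $p_e=\dim P_e$.

\begin{lemma}\label{lem:count}
For every $e\geq0$,
\[
\dim(\cC(G)\cap P_e)\geq p_e-\dim Q(X)\sum_{j=2}^e\binom{m+j-3}{j-2}p_{e-j}.
\]
\end{lemma}
\begin{proof}
Let $K[W]$ be the ring of polynomials on $W$, graded by degree. Let $I$ be the ideal generated by the quadratic forms $a\mapsto\phi(a,a)$, where $\phi$ ranges over the bilinear forms that annihilate $Q(X)$. Every element of $I$ vanishes on every facet. Every quadratic form is the diagonal of a bilinear form, so $\dim(K[W]/I)_2\leq\dim Q(X)$. For $j\geq2$, the space $(K[W]/I)_j$ is spanned by products of elements of degrees $2$ and $j-2$. Therefore
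\begin{equation}\label{eq:hj}
\dim(K[W]/I)_j\leq\dim Q(X)\binom{m+j-3}{j-2}.
\end{equation}

Choose for each $F\in P_e$ a representing polynomial of weighted degree at most $e$, depending linearly on $F$. If $g=g_0+g_1+\dots+g_s$ with $g_0=1$, then the degree-$i$ component of $g(1+a)$ is $g_i+g_{i-1}a$. This is homogeneous of weight $i$ when the coordinates of $a$ have weight $1$. Substituting into the representative and sorting by degree in $a$, we obtain
\[
F(g(1+a))=F(g)+\sum_{j=1}^eF_j(g,a)\qquad(g\in G,\ a\in S(X)\cup\{0\}),
\]
where $F_j\in P_{e-j}\otimes K[W]_j$ depends linearly on $F$.

If $F_j\in P_{e-j}\otimes I_j$ for all $j\geq2$, then only $F(g)$ and the linear term $F_1$ survive on facets, so $F$ is locally affine. This requirement consists of $\sum_{j\geq2}p_{e-j}\dim(K[W]/I)_j$ linear conditions on $F$. The lemma now follows from \eqref{eq:hj}.
\end{proof}

\subsection{Abelian lifts preserve thinness}

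\begin{proposition}\label{prop:abelian}
Let $X$ be thin in $W$, and assume $|k|>32$. Take $B=K\oplus W$ with $W\cdot W=0$, and let $C=\cC(G)\cap P_{32}$. Then $C$ is separating, $\dim C\leq m^{32}$, and every lift of $X$ by $(G,C)$ is thin in $C^*$.
\end{proposition}
\begin{proof}
We identify $G$ with the additive group $\spn_kS(X)$. The space $C$ is translation invariant and contains all polynomials of degree at most $1$, so it is separating.

Put $\nu_e=\binom{m+e}{e}$. The group $G$ contains the $k$-span of a $K$-basis of $W$, and $|k|>32$. So a polynomial of degree at most $32$ is determined by its values on $G$, and $p_e=\nu_e$ for $e\leq32$. In particular, $\dim C\leq\nu_{32}\leq m^{32}$.

For $e=32$, the sum in Lemma~\ref{lem:count} counts the monomials of degree at most $30$ in $2m$ variables. It therefore equals
\[
\binom{2m+30}{30}\leq2^{30}\nu_{30}\leq2^{30}\cdot\frac{32^2}{m^2}\,\nu_{32}=\frac{2^{40}}{m^2}\,\nu_{32}.
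\]
By thinness, $\dim C\geq\nu_{32}/2$.

Now let $X'$ be a lift. By item~\ref{it:vec} of Lemma~\ref{lem:homog}, $Q(X')$ lies in the span of the tensors $\delta_x\otimes\delta_{x+a}$, with $x\in G$ and $a\in S(X)\cup\{0\}$. Dually, $\dim Q(X')$ is at most the dimension of the space spanned by the functions
\[
(x,a)\mapsto F(x)F'(x+a)\qquad(F,F'\in C)
\]
on this set of pairs.

The polynomial $t\mapsto F'(x+ta)$ has degree at most $32<|k|$ and is affine as a function on $k$. It thus has degree at most $1$, so $F'(x+a)=F'(x)+\sum_ia_i\,\partial_iF'(x)$. Each function above is therefore of the form $f(x)+\sum_{i=1}^ma_if_i(x)$, with $\deg f\leq64$ and $\deg f_i\leq63$. Hence
\[
\dim Q(X')\leq\nu_{64}+m\nu_{63}\leq65\,\nu_{64}.
\]
Since $m\geq2^{20}$ and $\binom{64}{32}\geq2^{64}/65$, we have
\[
\frac{\nu_{64}}{\nu_{32}^2}=\binom{64}{32}^{-1}\prod_{i=1}^{32}\frac{m+32+i}{m+i}\leq2\cdot65\cdot2^{-64}.
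\]
Combining these bounds gives $\dim Q(X')\leq8\cdot65^2\cdot2^{-64}(\dim C)^2\leq2^{-48}(\dim C)^2$. Also $S(X')$ spans $C^*$ by Corollary~\ref{cor:lift}, so $X'$ is thin.
\end{proof}

\subsection{Nonabelian lifts with large span}

\begin{proposition}\label{prop:nonabelian}
Let $X$ be thin in $W$, and write $|K|=2^b$. For infinitely many $s$, there is a development $G$ of $X$ such that $\cC(G)$ is separating and
\[
\log|G|\leq2bm^s,\qquad\log\dim\cC(G)\geq\frac{2^s}{bs^2}-1.
\]
\end{proposition}
\begin{proof}
Let $\bigoplus_{i\geq0}B_i$ be the tensor algebra of $W$ modulo the two-sided ideal generated by $Q(X)$. Write $B^{(s)}$ for its quotient by the part of degree greater than $s$, and $G^{(s)}$ for the group attached to $B^{(s)}$ in Section~\ref{sec:count}. By the remarks there, $\cC(G^{(s)})$ is separating. Since $\dim B_i\leq m^i$, we have $\log|G^{(s)}|\leq2bm^s$.

\emph{Growth of the algebra.} The space $B_{i+1}$ is the quotient of $B_i\otimes W$ by the image of $B_{i-1}\otimes Q(X)$. This gives the Golod--Shafarevich inequality
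\[
\dim B_{i+1}\geq m\dim B_i-\tfrac14m^2\dim B_{i-1}.
\]
By induction, $\dim B_{i+1}\geq(m/2)\dim B_i$. So $\dim B_e\geq(m/2)^e$ for all $e$.

\emph{Growth of the group.} The kernel of the surjection $G^{(i)}\to G^{(i-1)}$ is $1+L_i$ for an additive subgroup $L_i\subseteq B_i$. Put $\ell_i=\dim_{\bF_2}L_i$. Fix $e$. For each $i\leq e$, choose elements $g_{i,1},\dots,g_{i,\ell_i}\in G^{(e)}$ whose images in $G^{(i)}$ form a basis of $1+L_i$. Then $g_{i,j}-1$ has no component of degree less than $i$.

Removing one layer at a time shows that every element of $G^{(e)}$ is an ordered product $\prod_{i,j}g_{i,j}^{\epsilon_{i,j}}$ with $\epsilon_{i,j}\in\{0,1\}$. The $K$-span of $G^{(e)}$ is a subalgebra containing $S(X)$, so it is all of $B^{(e)}$. Expanding $g_{i,j}=1+(g_{i,j}-1)$, we see that $B^{(e)}$ is spanned by the ordered products $\prod_{i,j}(g_{i,j}-1)^{\epsilon_{i,j}}$. Such a product vanishes if $\sum_{i,j}i\epsilon_{i,j}>e$. Hence for $y=4/m$,
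\[
(m/2)^e\leq\#\Big\{\epsilon:\sum_{i,j}i\epsilon_{i,j}\leq e\Big\}\leq y^{-e}\prod_{i\leq e}(1+y^i)^{\ell_i}.
\]
Thus $\prod_{i\leq e}(1+y^i)^{\ell_i}\geq2^e$ for every $e$, and so $\sum_i\ell_iy^i$ diverges. It follows that $\ell_s\geq(m/4)^s/s^2$ for infinitely many $s$. Fix such an $s$, and let $G=G^{(s)}$.

\emph{Counting functions.} The group $L_s$ contains $\kappa\geq\ell_s/b$ vectors that are linearly independent over $K$. Choose linear forms $f_1,\dots,f_\kappa$ on $B_s$ dual to them. On subset sums of these vectors, $(f_1,\dots,f_\kappa)$ takes every value in $\{0,1\}^\kappa$. So the monomials $\prod_{i\in T}f_i$, for $T\subseteq[\kappa]$, are linearly independent functions on $1+L_s\subseteq G$. The monomial indexed by $T$ has weight $s|T|$. With $t=8/m$, we therefore have
\[
(1-t)\sum_{e\geq0}p_et^e\geq(1+t^s)^\kappa\geq2^{\kappa t^s}\geq2^{2^s/(bs^2)}.
\]
The series converges because $p_e\leq|G|$. Multiplying the inequality of Lemma~\ref{lem:count} by $t^e$ and summing over $e$ gives
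\[
\frac{\dim\cC(G)}{1-t}\geq\Big(1-\dim Q(X)\,t^2(1-t)^{-m}\Big)\sum_{e\geq0}p_et^e.
\]
Since $t\leq1/2$, we have $(1-t)^{-m}\leq4^{tm}=2^{16}$. So $\dim Q(X)\,t^2(1-t)^{-m}\leq2^{-41}\cdot2^6\cdot2^{16}<1/2$. The last two displays now give the claimed bound on $\dim\cC(G)$.
\end{proof}

\subsection{Assembling the construction}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
Let $\epsilon=1/(d+1/\lambda)$ and $h=\lceil\log(1/\epsilon)\rceil+d+42$. Fix a tower of fields
\[
K=k_0\supset k_1\supset\dots\supset k_{d-1}=\bF_2,\qquad[k_j:k_{j+1}]=h.
\]
For $j\leq d-2$ we then have $|k_j|>32$ and $|k_{j+1}|^{j+1}/|k_j|\leq\epsilon$. We will construct $(j+1)$-dimensional $k_j$-Grassmannian complexes $X_j$ for $0\leq j\leq d-1$.

Put $m_0=2^{42}$, so that $|K|\geq m_0/\epsilon$. Let $X_0$ consist of the lines $K\cdot(1,z,\dots,z^{m_0-1})$ in $K^{m_0}$, for $z\in K$. These lines span $K^{m_0}$. The space $Q(X_0)$ consists of Hankel matrices, so its dimension is less than $2m_0=2^{-41}m_0^2$. Thus $X_0$ is thin.

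Next we bound the expansion of the graph $\Cay(X_0)$. Its nontrivial characters correspond to the nonzero polynomials over $K$ of degree less than $m_0$. If such a polynomial vanishes on a fraction $\pi$ of $K$, then the eigenvalue is $\pi-(1-\pi)/(|K|-1)$. Hence $\lambda(\Cay(X_0))\leq m_0/|K|\leq\epsilon$.

For $1\leq j\leq d-2$, let $X_j$ be the lift of $X_{j-1}$ over $k_j$ given by Proposition~\ref{prop:abelian}. Each of these complexes is thin. In particular, $X_{d-2}$ is thin in a space of dimension $m$, where $\log m\leq42\cdot32^{d-2}$. Everything so far depends only on $d$ and $\lambda$. Finally, take $s$ and $G$ from Proposition~\ref{prop:nonabelian}, and let $X=X_{d-1}$ be the lift of $X_{d-2}$ by $(G,\cC(G))$ over $\bF_2$.

\emph{Expansion.} In the first lift, $\beta(\cL)$ is isomorphic to $\Cay(X_0)$. So $\lambda(X_1)\leq\epsilon$ by Lemma~\ref{lem:homog}. Corollary~\ref{cor:lift} and induction give $\lambda(X_j)\leq1/(1/\epsilon-j+1)$ for $1\leq j\leq d-1$. By Lemma~\ref{lem:global},
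\[
\lambda(X)\leq\lambda(Y)\leq\frac1{1/\epsilon-d+1}\leq\lambda.
\]

\emph{Degree.} Corollary~\ref{cor:lift} gives the bounds on faces per edge and facets per vector. It also gives $n\geq\dim\cC(G)$ and $\deg(Y)=O_{d,\lambda}(|G|)$. For all sufficiently large $s$ from Proposition~\ref{prop:nonabelian}, we therefore have $\log n\geq2^{2s/3}$ and
\[
\log\deg(Y)\leq2bm^s+O_{d,\lambda}(1)\leq m^{4s/3}\leq(\log n)^{2\log m}\leq(\log n)^{32^d}.\qedhere
\]
\end{proof}

\section{Polynomial degree up to dimension seven}\label{sec:poly}

In this section, we prove the following theorem with a single lift.

\begin{theorem}\label{thm:poly}
Let $q\geq256$ be a power of $2$, and let $2\leq d\leq7$. There are $d$-dimensional $\bF_2$-Grassmannian complexes $X'$ with $n=\dim\spn S(X')$ arbitrarily large, such that $Y=\Cay(X')$ satisfies
\[
\lambda(Y)\leq\frac{64}{q-64},\qquad\deg(Y)=O_q\big(n^{249^2\log q}\big).
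\]
Every edge of $Y$ lies in $O_q(1)$ faces.
\end{theorem}

Theorem~\ref{thm:polyinf} follows by taking $q=\Theta(1/\lambda)$. Throughout this section, $k=\bF_q$.

We use standard facts on Chevalley groups \cite{Car72,Ste68}. Let $\fe$ be the Chevalley $\bZ$-form of the Lie algebra of type $E_8$, with root vectors $e_\alpha$. Write $\fe_R=\fe\otimes R$ for a commutative ring $R$. Normalize the invariant form by $(e_\alpha,e_{-\alpha})=1$. It is unimodular on $\fe$, and hence nondegenerate over every field. We have $[e_\alpha,[e_\alpha,y]]=-2(e_\alpha,y)e_\alpha$. The maps
\[
x_\alpha(t):y\mapsto y+t[e_\alpha,y]-t^2(e_\alpha,y)e_\alpha\qquad(t\in R)
\]
preserve the bracket and the form on $\fe_R$. They satisfy $x_\alpha(t)x_\alpha(t')=x_\alpha(t+t')$. When $\alpha+\alpha'$ is a root, the commutator of $x_\alpha(t)$ and $x_{\alpha'}(t')$ is $x_{\alpha+\alpha'}(\pm tt')$.

For a field $K$, let $E(K)$ be the group generated by the $x_\alpha(t)$ with $t\in K$. If $K\supseteq k$ is finite, then an element of $E(K)$ whose matrix has entries in $k$ lies in $E(k)$. This follows from the uniqueness of the Bruhat normal form.

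\subsection{A Grassmannian complex of root elements}

Number the simple roots so that $1,3,4,5,6,7,8$ is a path in the Dynkin diagram and $2$ is adjacent to $4$. Let $\omega_1,\dots,\omega_8$ be the fundamental weights. The highest root is $\theta=\omega_8$. Put $\theta_1=\theta$ and $\theta_{i+1}=\theta_i-\alpha_{9-i}$ for $1\leq i\leq5$. Explicitly,
\begin{equation}\label{eq:thetas}
(\theta_1,\dots,\theta_6)=(\omega_8,\ \ \omega_7-\omega_8,\ \ \omega_6-\omega_7,\ \ \omega_5-\omega_6,\ \ \omega_4-\omega_5,\ \ \omega_2+\omega_3-\omega_4).
\end{equation}
These are roots. Their pairwise differences are also roots, so their pairwise inner products equal $1$. Let $A_j=\spn_k\{e_{\theta_1},\dots,e_{\theta_j}\}$ for $0\leq j\leq6$, and let $X$ be the orbit of $A_6$ under $E(k)$.

\begin{lemma}\label{lem:E8}
The complex $\beta(X)$ is regular, $\lambda(X)\leq1/(q-4)$, and $S(X)=E(k)e_\theta$. If $a,b$ lie in a common facet, then for all $y$,
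\begin{equation}\label{eq:singular}
[a,b]=0,\qquad(a,b)=0,\qquad[a,[b,y]]=-(a,y)b-(b,y)a.
\end{equation}
\end{lemma}
\begin{proof}
For a simple root $\alpha_l$, the map $x_{\pm\alpha_l}(t)$ fixes $e_{\theta_i}$ unless $(\theta_i,\pm\alpha_l)=-1$. In that case it adds $t\,e_{\theta_i\pm\alpha_l}$. Together with \eqref{eq:thetas}, this has two consequences.

First, the maps $x_{\pm\alpha_l}(t)$ with $4\leq l\leq8$ generate a group that acts on $A_6$ as $\mathrm{SL}_6(k)$. So $E(k)$ is transitive on $S(X)$, and on chains of faces of any prescribed dimensions. In particular, $\beta(X)$ is regular.

Second, the Borel subgroup stabilizes each $A_j$. The stabilizer of $A_j$ is therefore the standard parabolic subgroup that omits a set $J_j$ of nodes, where
\[
J_0=\emptyset,\qquad J_j=\{9-j\}\quad(1\leq j\leq5),\qquad J_6=\{2,3\}.
\]

Consider a face of $\beta(X)$ of size $j\leq4$. By transitivity, we may assume that it spans $A_j$. Let $\bfG_j$ be the graph on the $(j+1)$-dimensional faces of $X$ containing $A_j$, in which two faces are adjacent if they span a $(j+2)$-dimensional face. By regularity, the link graph is obtained from $\bfG_j$ by replacing each vertex with the same number of copies.

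The stabilizer of $A_j$ is transitive on pairs of incident faces of dimensions $j+1$ and $j+2$ that contain $A_j$. Since $J_{j+1}$ and $J_{j+2}$ are disjoint, this group is generated by its subgroups stabilizing $A_{j+1}$ and $A_{j+2}$. Hence $\bfG_j$ is connected.

For $j=4$, deleting node $5$ leaves the path $1,3,4,2$ as a component, and this path contains $J_5$ and $J_6$. So the $5$-dimensional faces containing $A_4$ correspond to the $3$-dimensional subspaces of $k^5$. The facets containing $A_4$ correspond to flags of dimensions $(2,4)$ in $k^5$, and incidence is containment. Thus $\bfG_4$ is the Grassmann graph of $3$-dimensional subspaces of $k^5$. Its adjacency eigenvalues are
\[
q(q+1)(q^2+q+1),\qquad q^3+q^2-1,\qquad-(q+1)
\]
\cite[Section~9.3]{BCN89}, so $\lambda(\bfG_4)\leq1/q$. Four applications of Theorem~\ref{thm:trickle} give $\lambda(X)\leq1/(q-4)$.

By bilinearity and invariance, it suffices to prove \eqref{eq:singular} over $\bZ$ for $a=e_{\theta_i}$ and $b=e_{\theta_j}$. The first two identities hold because $\theta_i+\theta_j$ is neither a root nor zero. The third is known when $i=j$. When $i\neq j$, the vector $a+b$ is the image of $a$ under $x_{\theta_j-\theta_i}(\pm1)$. So each of $v=a,b,a+b$ satisfies $[v,[v,y]]=-2(v,y)v$. Subtracting these identities and dividing by $2$ gives the claim.
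\end{proof}

\subsection{Correlation functions}

For a field $K$, put $M=\fe_K\oplus K$. For $z\in K$ and $a\in\fe_K$, define a linear map on $M$ by
\begin{equation}\label{eq:uz}
u_z(a)(y,c)=\big(y+z[a,y]-z^2(a,y)a,\ \ c-(a,y)\big).
\end{equation}
We let $\gamma\in E(K)$ act on $M$ by $\gamma(y,c)=(\gamma y,c)$. Then $\gamma u_z(a)\gamma^{-1}=u_z(\gamma a)$.

The form in the next lemma is the usual correlation function of an affine Lie algebra at level $1$ (see \cite{FZ92}). We include the derivation because we need it in characteristic $2$.

\begin{lemma}\label{lem:psi}
Let $m\geq2$, and let $z_1,\dots,z_m$ be distinct elements of a field $K$. There is a multilinear form $\Psi:M^m\to K$ with the following properties, where $\xi_i=(y_i,c_i)$.
\begin{enumerate}
\item[(a)] $\Psi(\gamma\xi_1,\dots,\gamma\xi_m)=\Psi(\xi_1,\dots,\xi_m)$ for all $\gamma\in E(K)$.
\item[(b)] $\Psi(u_{z_1}(te_\theta)\xi_1,\dots,u_{z_m}(te_\theta)\xi_m)$ is a polynomial in $t$ of degree at most $1$.
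\item[(c)] If every $y_i$ is a multiple of $e_{-\theta}$, then $\Psi(\xi_1,\dots,\xi_m)=c_1\cdots c_m$.
\item[(d)] If $\xi_i=(0,1)$ for all $i\geq3$, then $\Psi(\xi_1,\dots,\xi_m)=c_1c_2+(y_1,y_2)/(z_2-z_1)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first work in characteristic $0$, with indeterminates $z_i$. The basic representation of affine $E_8$ \cite[Chapters~7 and~10]{Kac90} is a graded complex vector space $H=\bigoplus_{j\geq0}H_j$ with $H_0=\bC v$. For $y\in\fe_\bC$ and $j\in\bZ$ it carries an operator $y_{(j)}$, linear in $y$, that lowers degree by $j$. These operators satisfy
\[
[y_{(j)},y'_{(l)}]=[y,y']_{(j+l)}+j\,\delta_{j+l,0}\,(y,y'),\qquad y_{(j)}v=0\ \ (j\geq0),\qquad\big((e_\theta)_{(-1)}\big)^2v=0.
\]
Let $v^*:H\to\bC$ extract the coefficient of $v$. Then $v^*y_{(j)}=0$ for $j\leq0$. For $\xi=(y,c)$, define formal series
\[
\xi(z)=c+\sum_{j\in\bZ}y_{(j)}z^{j-1},\qquad\Psi(\xi_1,\dots,\xi_m)=v^*\xi_1(z_1)\cdots\xi_m(z_m)v.
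\]
The commutation relation gives
\begin{equation}\label{eq:comm}
[a_{(j)},\xi(z)]=\big(z^{-j}[a,y],\ jz^{-j-1}(a,y)\big)(z).
\end{equation}

In $\xi_1(z_1)$, the operators with $j\leq0$ are killed by $v^*$. We move the operators with $j\geq1$ to the right until they kill $v$. Summing \eqref{eq:comm} over $j\geq1$ against $z_1^{j-1}$ yields
\begin{equation}\label{eq:ward}
\Psi(\xi_1,\dots,\xi_m)=c_1\Psi(\xi_2,\dots,\xi_m)+\sum_{i=2}^m\Psi\Big(\xi_2,\dots,\Big(\frac{[y_1,y_i]}{z_i-z_1},\frac{(y_1,y_i)}{(z_i-z_1)^2}\Big),\dots,\xi_m\Big).
\end{equation}
Here the new argument replaces $\xi_i$, the fractions are expanded in powers of $z_1/z_i$, and the empty product has $\Psi=1$. Let
\[
R=\bZ\big[z_1,\dots,z_m,\ (z_i-z_j)^{-1}\ (i\neq j)\big].
\]
By induction, the value of $\Psi$ on arguments in $\fe\oplus\bZ$ is the expansion of an element of $R$ in the region $|z_1|\ll\dots\ll|z_m|$. Expansion is injective, so we may regard $\Psi$ as an $R$-multilinear form on $\fe_R\oplus R$.

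Properties (c) and (d) follow from \eqref{eq:ward}, together with the fact that the argument $(0,1)$ contributes the factor $1$ to the product defining $\Psi$.

Write $\Pi=\xi_1(z_1)\cdots\xi_m(z_m)$. By \eqref{eq:comm} with $j=0$, applying $x_\alpha(t)$ to all arguments replaces $\Pi$ by $\exp(t\ad(e_\alpha)_{(0)})\Pi$. The operator $(e_\alpha)_{(0)}$ kills both $v$ and $v^*$. Hence $\Psi$ is invariant under $x_\alpha(t)$.

Now put $D=(e_\theta)_{(-1)}$. By \eqref{eq:comm} with $j=-1$, commutation with $D$ acts on $\xi(z)$ through the nilpotent map $(y,c)\mapsto(z[e_\theta,y],-(e_\theta,y))$. The exponential of $t$ times this map is $u_z(te_\theta)$. Since $v^*D=0$, the coefficient of $t^j$ in (b) is
\[
\frac1{j!}\,v^*\big((\ad D)^j\Pi\big)v=\frac{(-1)^j}{j!}\,v^*\Pi D^jv.
\]
This vanishes for $j\geq2$.

The maps $x_\alpha(t)$ and $u_{z_i}(te_\theta)$ have entries in $R[t]$. So invariance under $x_\alpha(t)$, and also (b), (c), and (d), are identities over $R[t]$. They remain true after applying the homomorphism $R\to K$ determined by the given elements $z_i\in K$.
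\end{proof}

\subsection{The development}

Fix $m\geq2$ and $K=\bF_{q^m}$. Choose $z$ with $K=k(z)$, and put $z_i=z^{q^{i-1}}$ for $i\in[m]$. These elements are distinct and nonzero. For $a\in S(X)\cup\{0\}$, let $u(a)=u_z(a)$.

Substituting \eqref{eq:singular} into \eqref{eq:uz} shows that $u(a)u(b)=u(a+b)$ whenever $a,b$ lie in a common facet. So the group $G\subseteq\mathrm{GL}(M)$ generated by the $u(a)$ is a development of $X$. Since $\dim_KM=249$, we have $|G|\leq q^{249^2m}$.

\begin{proposition}\label{prop:E8}
The space $\cC(G)$ is separating, and $\dim_K\cC(G)\geq2^m$.
\end{proposition}
\begin{proof}
Let $\Fr$ raise each coordinate of $M$, taken in the Chevalley basis, to the $q$th power. For $\xi=(\xi_1,\dots,\xi_m)\in M^m$, define
\[
F_\xi(g)=\Psi\big(g^{-1}\xi_1,\ \Fr(g^{-1}\xi_2),\ \dots,\ \Fr^{m-1}(g^{-1}\xi_m)\big).
\]

\emph{These functions are locally affine.} Let $a\in S(X)$ and $t\in k$. Since $ta\in\fe_k$, we have $\Fr^{i-1}\circ\,u(-ta)=u_{z_i}(-ta)\circ\Fr^{i-1}$. Write $a=\gamma e_\theta$ with $\gamma\in E(k)$. Parts (a) and (b) of Lemma~\ref{lem:psi} then show that $t\mapsto F_\xi(gu(ta))$ is affine, for every $g\in G$.

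Consequently, on any facet, the function $f(a)=F_\xi(gu(a))-F_\xi(g)$ is affine along every affine line, and $f(0)=0$. So $f(ta)=tf(a)$ and $f(ta+(1-t)b)=tf(a)+(1-t)f(b)$ for all $t\in k$. Taking $t\neq0,1$ shows that $f$ is additive, and hence $k$-linear.

\emph{Separation.} Every $g\in G$ has the form $g(y,c)=(\bar gy,\ c+\ell_g(y))$, with $\bar g\in E(K)$ and $\ell_g$ linear. For $\xi=((y,0),(0,1),\dots,(0,1))$, part (d) gives $F_\xi(g)=\ell_{g^{-1}}(y)$. In particular $F_\xi(u(a))=(a,y)$, which proves (S1).

Suppose that $\delta_h=\delta_1$. The same functions show that $\ell_{h^{-1}}=0$, so $h$ acts on $M$ as $\bar h$. Taking $\xi=((y,0),(y',0),(0,1),\dots,(0,1))$ now gives
\[
\big(\bar h^{-1}y,\ \Fr(\bar h^{-1}y')\big)=(y,\Fr y')=\big(\bar h^{-1}y,\ \bar h^{-1}\Fr y'\big)\qquad\text{for all }y,y'.
\]
By nondegeneracy, $\bar h$ commutes with $\Fr$, so $\bar h\in E(k)$. Then $hu(A)h^{-1}=u(\bar hA)$ for every facet $A$, which proves (S2).

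\emph{Elements of $G$.} Let $K[\varepsilon]$ be the ring of dual numbers, with $\varepsilon^2=0$. The maps $\gamma(1+\varepsilon\ad a)$, for $\gamma\in E(K)$ and $a\in\fe_K$, form a group of automorphisms of $\fe_{K[\varepsilon]}$. Such a map determines $a$, because $\fe_K$ is perfect and has a nondegenerate invariant form, and so has trivial center. By invariance of the form, sending $\gamma(1+\varepsilon\ad a)$ to
\[
(y,c)\mapsto(\gamma y,\ c-(a,y))
\]
defines a representation of this group on $M$.

For a polynomial $p\in k[\tau]$, let $U_\alpha(p)$ be the image of
\[
x_\alpha(p(z+\varepsilon))=x_\alpha(p(z))\,\big(1+\varepsilon p'(z)\ad e_\alpha\big)
\]
in this representation. Then $U_\alpha$ is additive in $p$, and it satisfies the same commutator relations as $x_\alpha$. For $t\in k$, we have $U_\alpha(t\tau)=u(te_\alpha)$. This lies in $G$, because all root vectors are conjugate under $E(k)$. Every root is a sum of two roots, so induction on $i$ with the commutator relations gives $U_\alpha(t\tau^i)\in G$ for all $i\geq1$. Thus $U_\alpha(p)\in G$ whenever $p(0)=0$.

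Let $\mu$ be the minimal polynomial of $z$ over $k$, and take $p=\tau\mu w$ with $w\in k[\tau]$. Then $p(z)=0$, while $p'(z)=z\mu'(z)w(z)$ ranges over all of $K$. So for every $\eta\in K$ there is an element $g_\eta\in G$ with $g_\eta^{-1}(e_{-\theta},0)=(e_{-\theta},\eta)$.

\emph{Independence.} For $T\subseteq[m]$, let $\xi^T$ have entry $(e_{-\theta},0)$ at positions in $T$, and entry $(0,1)$ elsewhere. By part (c),
\[
F_{\xi^T}(g_\eta)=\eta^{\sum_{i\in T}q^{i-1}}.
\]
These $2^m$ exponents are distinct and less than $|K|$. Hence the functions $F_{\xi^T}$ are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
First let $d=7$. Take $X'$ to be the lift of $X$ by $(G,\cC(G))$ over $\bF_2$. By Lemma~\ref{lem:E8} and Corollary~\ref{cor:lift},
\[
\lambda(X')\leq\max\{1/(q-5),\ 2^6/q\}=64/q.
\]
So $\lambda(Y)\leq64/(q-64)$ by Lemma~\ref{lem:global}. The complex $X$ does not depend on $m$. Corollary~\ref{cor:lift} and Proposition~\ref{prop:E8} therefore show that $n\geq2^m$, that each edge lies in $O_q(1)$ faces, and that
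\[
\deg(Y)=O_q(|G|)=O_q\big(q^{249^2m}\big)=O_q\big(n^{249^2\log q}\big).
\]

A complex whose vertex links are all isomorphic to one regular complex is itself regular. So Lemma~\ref{lem:E8}, Proposition~\ref{prop:affine}, and Lemma~\ref{lem:homog} imply that $Y$ is regular. For $d<7$, we take the $d$-skeleton of $Y$. This is the Cayley complex of the $d$-dimensional faces of $X'$, and it satisfies the same bounds.
\end{proof}

\section{Homology of quotients}\label{sec:hom}

In this section, we combine our constructions with the quotienting method of \cite{Gol23}.

\begin{proof}[Proof of Corollary~\ref{cor:hom}]
Let $\Cay(X)$ be a complex over $\bF_2^n$ from Theorem~\ref{thm:quasi}, or from Theorem~\ref{thm:poly} if $d\leq7$. Put $S_0=S(X)\cup\{0\}$. Choose a subspace $Z\subseteq\bF_2^n$ that is maximal subject to $Z\cap(S_0+S_0)=\{0\}$. By maximality, every coset of $Z$ meets $S_0+S_0$. So $N=|\bF_2^n/Z|$ satisfies
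\[
n\leq N\leq|S_0|^2\leq\deg(\Cay(X))^2,
\]
where the first inequality holds because $S_0$ spans $\bF_2^n$ and injects into $\bF_2^n/Z$.

Let $\bar X$ be the image of $X$ in $\bF_2^n/Z$, and let $Y=\Cay(\bar X)$. Then $\beta(\bar X)\cong\beta(X)$, so the quotient map $\Cay(X)\to Y$ is an isomorphism on vertex links. The spectrum of the $1$-skeleton of $Y$ is contained in that of $\Cay(X)$. Hence $\lambda(Y)\leq\lambda(\Cay(X))$.

The quotient map is a connected covering with deck group $Z$. So $H_1(Y;\bF_2)$ surjects onto $Z$, and for large $n$,
\[
\dim H_1(Y;\bF_2)\geq n-\log N\geq n/2.
\]
Theorem~\ref{thm:quasi} gives $\log N\leq2(\log n)^{32^d}$, and Theorem~\ref{thm:poly} gives $N\leq n^{O_\lambda(1)}$. These imply the two stated bounds.
\end{proof}

\end{document}
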